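# Pairs of embedded spheres of prescribed mean curvature: an area gap and pinching at every scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazurowski and Zhou proved that the unit three-sphere contains two embedded spheres of prescribed mean curvature $h$ when $h$ is admissible and $|h|<0.547\ldots$. We remove admissibility and raise the constant to $0.626\ldots$, and to $0.960\ldots$ when $h\ge0$. We also treat arbitrarily large $h$, assuming only $\max h\le\frac{13}{12}\min h$. The method applies to non-round metrics: every $\frac34$-pinched three-sphere contains two embedded spheres of any given positive constant mean curvature.

## 1. Introduction

Mean curvature is the sum of the principal curvatures, with the sign for which a ball of radius $r$ in the unit sphere has $H=2\cot r$. An *$h$-sphere* is a domain $\Omega$ whose boundary is a smoothly embedded two-sphere with $H=h$. Such domains are critical points of
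$$\mathcal A^h(\Omega)=|\partial\Omega|-\int_\Omega h .$$
Different $h$-spheres have different boundaries, unless they are the two sides of a minimal sphere contained in $\{h=0\}$. This cannot happen if $h>0$, or if $h$ is admissible in the sense of [MZ].

### Previous results

Let $h_0=0.547\ldots$ be the real root of $\pi x^3+2x^2+4\pi x=8$. In the unit $S^3$, Sarnataro and Stryker [SS] found one $h$-sphere for positive or generic $h$ with $|h|\le0.547$. Mazurowski and Zhou [MZ] found two for admissible $h$ with $|h|<h_0$, and left open whether $h_0$ is sharp. To my knowledge theirs is the best result to date.

Rosenberg and Smith [RS] conjectured that every positively curved three-sphere contains an embedded sphere of any constant mean curvature $c$. Torralbo's Berger spheres [To] show that a further hypothesis is needed. Cheng and Zhou [CZ] obtained one branched immersed sphere for every $c$ when $\mathrm{Ric}>0$; see [GZ1] for variable $h$.

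Embedded spheres are known for small $c$ in nearly round metrics [SS], and for very large mean curvature by perturbation [Ye, PX, EFP]. For $c=0$, Wang and Zhou [WZ] found two in every metric.

### New results

In the next two theorems $h$ is smooth, $a=\min h$ and $b=\max h$. There is no genericity assumption and no condition on the derivatives of $h$.

**Theorem 1.** *The unit three-sphere contains at least two $h$-spheres in each of the following cases:*

1. $\max|h|<\sqrt{6\sqrt3-10}=0.626\ldots$;
2. $0\le h<\sqrt{12/13}=0.960\ldots$;
3. $a\ge0$ *and* $b-a\le\frac1{12}\sqrt{4+a^2}$. *This holds whenever* $0<b\le\frac{13}{12}a$.

**Theorem 2.** *Let $g$ be a metric on $S^3$ with $\sec\le1$ and $\mathrm{Ric}\ge\frac32$, for example one with $\frac34\le\sec\le1$. If $a\ge0$ and $b-a\le\frac1{40}\sqrt{3+a^2}$, then $(S^3,g)$ contains at least two $h$-spheres. In particular, for every $c>0$ it contains two distinct embedded spheres of constant mean curvature $c$.*

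Theorem 1(1) strictly contains the main theorem of [MZ], so $h_0$ is not sharp. Theorem 2 proves the Rosenberg–Smith conjecture, and the two-sphere and twin bubble conjectures stated in [MZ], for these pinched metrics. I do not claim that the constants are optimal, and the unpinched problem is not settled here.

Cases (1) and (2) rest on a quantitative form of the Hopf–Almgren theorem.

**Theorem 3.** *Let $\Sigma$ be an immersed two-sphere in the unit $S^3$ with $|H|\le c$, and let $\bar H$ be the average of $H$. If $w:=(1+c^2/4)|\Sigma|/4\pi<3/2$, then*
$$\int_\Sigma\Big(1+\frac{H^2}4\Big)-4\pi\ \le\ \frac{3(2-w)}{8(3-2w)}\int_\Sigma(H-\bar H)^2 .$$

We use the four-parameter family of geodesic spheres from [MZ], and their idea of finding a separating three-cycle in it. In place of Simon–Smith theory and the Smale conjecture, we deform maps $S^2\to S^3$ inside a region cut out by inequalities between energy and volume, in the spirit of Conley's isolating blocks. An obstruction to the deformation at the boundary of this region is an embedded sphere whose mean curvature is a convex combination of $h$ and constants. Theorem 3 and the Heintze–Karcher inequality exclude such spheres.

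## 2. Proof of Theorem 3

Bol's inequality says that a Riemannian disc with curvature $K\le1$, area $A$ and boundary length $\ell$ satisfies $\ell^2\ge A(4\pi-A)$. Its use to bound conformal factors is classical; see [Ba].

We also use Hersch's lemma [He, DE]. Let $\phi_\xi$, $\xi\in B^3$, be the standard Möbius dilations of $S^2$, with $\phi_0=\mathrm{id}$. For each nonzero finite measure $\mu$ without atoms there is a unique $\xi$, continuous in $\mu$, such that $(\phi_\xi)_*\mu$ is *balanced*, meaning that its barycenter is $0$.

**Lemma 4.** *Suppose a metric on $S^2$ has $K\le1$ and area $4\pi w$ with $w<2$. Then its Laplace eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ satisfy $\lambda_4\ge6(2-w)/w$.*

*Proof.* Write the metric as $\rho g_0$, with $g_0$ round and $\int y\,\rho\,dA_0=0$. Since $\lambda_4(g_0)=6$ and the Dirichlet integral is conformally invariant, it suffices to prove $\rho\le w/(2-w)$.

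Fix $n\in S^2$. Use coordinates with $\langle y,n\rangle=-\tanh t$ and $g_0=\operatorname{sech}^2t\,(dt^2+d\vartheta^2)$. Let $4\pi m(t)$ and $\ell(t)$ be the area and boundary length, in the metric $\rho g_0$, of the cap $\{\langle y,n\rangle>-\tanh t\}$. Then $m(t)\sim\rho(n)e^{2t}$ as $t\to-\infty$, and Cauchy–Schwarz gives $m'\ge\ell^2/8\pi^2$. Bol's inequality on the cap and on its complement gives
$$m'\ge2m(1-m),\qquad m'\ge2(w-m)\big(1-(w-m)\big).$$
Let $t(m)$ be the inverse function and put $\psi(m)=\frac12\log\frac m{1-m}$. For $0<m\le w/2$, integration gives
$$t(m)\le\psi(m)-\tfrac12\log\rho(n),\qquad t(w-m)\le t(w/2)+\psi(w/2)-\psi(m).$$
Hence
$$t(m)+t(w-m)\le\log\frac w{2-w}-\log\rho(n).$$
If the right side were negative, we would have $\int_0^w\tanh t(m)\,dm<0$. This contradicts balancing. ∎

*Proof of Theorem 3.* We combine the Codazzi and Bochner identities in the manner of [DT]. The Gauss equation gives $K\le K_0:=1+c^2/4$. By Lemma 4 and scaling,
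$$1-\frac{2K_0}{\lambda_4(\Sigma)}\ge\theta:=\frac{2(3-2w)}{3(2-w)}>0 .$$

Every vector field on $\Sigma$ has the form $X=\nabla f_1+J\nabla f_2$. Let $\mathcal DX$ be the trace-free symmetric part of $\nabla X$. Bochner's formula reads
$$\int|\mathcal DX|^2=\frac12\int\big((\Delta f_1)^2+(\Delta f_2)^2\big)-\int K|X|^2 .$$
Let $\mathcal X$ be the space of fields for which $f_1$ and $f_2$ are orthogonal to the first three nonconstant eigenfunctions. It has codimension six. Since $\int|X|^2=\int(|\nabla f_1|^2+|\nabla f_2|^2)$, we get
$$\int|\mathcal DX|^2\ge\frac\theta2\int\big((\Delta f_1)^2+(\Delta f_2)^2\big)\qquad\text{for }X\in\mathcal X. \tag{1}$$
Thus $\mathcal X$ is a complement to $\ker\mathcal D$, the six-dimensional space of conformal fields. The elliptic operator $\mathcal D$ is onto, because $S^2$ has no nonzero holomorphic quadratic differentials.

So the trace-free second fundamental form is $\mathring B=\mathcal DX$ for some $X\in\mathcal X$. The Codazzi equation $\operatorname{div}\mathring B=\frac12dH$ and (1) give
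$$\|\mathring B\|_2^2=\frac12\int(H-\bar H)\operatorname{div}X\le(2\theta)^{-1/2}\,\|H-\bar H\|_2\,\|\mathring B\|_2 .$$
By Gauss–Bonnet,
$$\int(1+H^2/4)-4\pi=\tfrac12\|\mathring B\|_2^2\le\frac1{4\theta}\|H-\bar H\|_2^2. \qquad∎$$

## 3. Comparison geometry

From now on $M=(S^3,g)$ has $\sec\le1$ and $\mathrm{Ric}\ge2\delta$, where $\delta=1$ (the round case) or $\delta=\frac34$. Then $\sec\ge\frac12$, so the injectivity radius is at least $\pi$ by Klingenberg's theorem. By Günther's inequality, balls of radius less than $\pi$ have at least their round volume. In particular $T:=|M|\ge2\pi^2$.

A *model ball* is a ball in the three-sphere of curvature $\delta$. The model ball with mean curvature $H=2\sqrt\delta\cot r$, $0<r<\pi$, has boundary area $S_\delta(H)$ and volume $v(H)S_\delta(H)$, where
$$S_\delta(H)=\frac{16\pi}{4\delta+H^2},\qquad v(H)=\frac{r-\sin r\cos r}{2\sqrt\delta\,\sin^2r}.$$
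The function $v$ is decreasing. We write $S=S_1$. For smooth domains in $M$, the Heintze–Karcher inequality [HK] states that
$$|\Omega|\le\int_{\partial\Omega}v(H). \tag{2}$$

The next lemma is a form of the Li–Yau inequality [LY], which is also the source of embeddedness in [SS, MZ].

**Lemma 5.** *Suppose a closed branched immersed surface in $M$ has bounded mean curvature and covers a point $q$ with multiplicity $\Theta$, counting branching. Then $\int(1+H^2/4)\ge4\pi\Theta$.*

*Proof.* Let $d=\operatorname{dist}(q,\cdot)$. On $\{0<d<\pi\}$ put $X=-\cot(d/2)\nabla d$ and $z=\langle X,\nu\rangle$. Hessian comparison gives $\operatorname{div}_\Sigma X\le1-z^2$, so
$$\operatorname{div}_\Sigma X^\top\le1-z^2+|Hz|\le1+H^2/4 .$$
Integrate over $\{s<d<r\}$. The inner boundary term tends to $4\pi\Theta$ as $s\to0$. By the coarea formula, the outer one tends to zero along a sequence $r\to\pi$. ∎

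Let $I$ be the isoperimetric profile of $M$. It is continuous, concave and symmetric about $T/2$, and $I(0)=0$. Where $I'$ exists, it is the mean curvature of a smooth isoperimetric region [BP, MJ].

Following Kleiner's argument [Kl], Lemma 5 gives $I'\ge2\sqrt{4\pi/I-1}$ almost everywhere on $(0,\pi^2)\cap\{I<4\pi\}$. The round profile satisfies this with equality. Separating variables, we obtain
$$I\ge I_{\rm round}\quad\text{on }[0,\pi^2]. \tag{3}$$

Call a pair $(a,k)$ *allowed* if $|a|<k$, $kv(a)<1$, and either $a\ge0$, or $\delta=1$ and $a\ge-2$. For such a pair put
$$\kappa=S(a)\big(1-kv(a)\big)>0 .$$
Let $V_*<\pi^2$ be the volume of the ball with mean curvature $k$ in the unit sphere.

**Lemma 6.** *Let $(a,k)$ be allowed.*

1. *If $\partial\Omega$ is an embedded sphere with $a\le H\le k$, then $\mathcal A^k(\Omega)\ge\kappa$.*
2. $I(V_*)-kV_*\ge\kappa$.
3. *For $j\ge0$ and $r\le3$, we have $\mathcal A^j(B_r(p))\le S_\delta(j)(1-jv(j))$.*
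4. $|B_3(p)|>V_*$ *and* $\mathcal A^k(B_3(p))<\kappa$.

*Proof.* (1) Write
$$S(H)(1-kv(H))=\frac{4\delta+H^2}{4+H^2}\cdot S_\delta(H)(1-kv(H)).$$
The first factor is nondecreasing on $[a,k]$. The second is $\mathcal A^k$ of a model ball. It is positive at $H=a$, and nondecreasing for $H\le k$ by the first variation formula. Therefore $1-kv(H)\ge\frac\kappa{4\pi}(1+H^2/4)$ on $[a,k]$. Now integrate, and use inequality (2) and Lemma 5.

(2) Part (1) also applies in the unit sphere, with the same $\delta$. Apply it to the ball with $H=k$ and use inequality (3).

(3) By Bishop–Gromov, $|\partial B_r(p)|$ is some fraction $\vartheta\le1$ of the model area, and $|B_r(p)|$ is at least $\vartheta$ times the model volume. So $\mathcal A^j(B_r(p))$ is at most $\vartheta$ times its model value. The model value has its maximum, which is positive, at $H=j$.

(4) We have $|B_3(p)|>\pi^2$. As in (3), it remains to show that the model ball of radius 3 has $\mathcal A^k<\kappa$. That ball has area less than $2\pi$, volume greater than $\pi^2$, and mean curvature less than $-2$. If $|a|\le2$, its value is less than $2\pi(1-kv(a))\le\kappa$. If $a>2$, its value is negative. ∎

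## 4. Maps from the two-sphere

Embed $M$ isometrically in a Euclidean space. For $\alpha>1$ close to 1, define on $X_\alpha=W^{1,2\alpha}(S^2,M)$
$$E(u)=\frac12\int\big((1+|du|^2)^\alpha-1\big)\ \ge\ D(u)=\frac12\int|du|^2 .$$
The signed volume of an extension of $u$ to $B^3$ defines a smooth map $X_\alpha\to\mathbb R/T\mathbb Z$; compare [CZ, §2]. Let $\tilde X_\alpha$ be the covering space of pairs $(u,V)$, where $V\in\mathbb R$ represents this volume. It is a complete Finsler manifold.

For a smooth function $f$ with average $\bar f$, choose $\omega_f$ with $d\omega_f=(f-\bar f)\,\mathrm{vol}$, and set
$$V_f=\bar fV+\int u^*\omega_f .$$
If $u$ parametrizes $\partial\Omega$ positively and $V=|\Omega|$, then $V_f=\int_\Omega f$.

Extend $I$ to a $T$-periodic function. It is even and subadditive, and
$$E\ge I(V)\quad\text{on }\tilde X_\alpha. \tag{4}$$
Indeed, for smooth $u$ the local degree of an extension is an integer-valued BV function on $M$. Its integral is $V$ modulo $T$, and its total variation is at most $D(u)$. The coarea formula and subadditivity give (4). The general case follows by density.

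Critical points of $E-V_f$ solve
$$\operatorname{tr}\nabla du+(\alpha-1)\frac{du(\nabla|du|^2)}{1+|du|^2}=-\frac{f(u)\,u_1\times u_2}{\alpha(1+|du|^2)^{\alpha-1}}, \tag{5}$$
where $u_1,u_2$ are the derivatives in a positive orthonormal frame. We use the following standard facts from [SU, §§2–3]; see [GZ1] for the theory with a volume term. Here $f$ ranges over a bounded subset of a finite-dimensional space of smooth functions.

* **Palais–Smale.** For fixed $\alpha$, a sequence with $E$ and $V$ bounded and $\|d(E-V_{f_i})(u_i)\|\to0$ has a convergent subsequence.
* **Regularity.** Critical points are smooth. On discs where $D$ is below a fixed threshold, they satisfy interior $W^{2,4}$ estimates that are uniform as $\alpha\to1$ and under rescaling.

Exactness of $f\,\mathrm{vol}$ plays no role in these facts. For the first, $|dV_f(u)\xi|\le\|f\|_\infty D(u)\|\xi\|_\infty$ and $W^{1,2\alpha}\subset C^0$ is compact. Smoothness is a local statement. The estimates use only the inequality $|\Delta u|\le C(\alpha-1)|\nabla^2u|+C|du|^2$.

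**Lemma 7.** *Let $\alpha_i\to1$, and let $f_i\to f$ in such a space, with $|f|\le k$. Let $u_i\in X_{\alpha_i}$ be critical for $E-V_{f_i}$, with $E(u_i)\le\Lambda<2S(k)$. Then a subsequence converges in $C^1$, either to a constant or to a smooth conformal embedding with $H=f$.*

*Proof.* A subsequence converges in $C^1_{\rm loc}$ away from finitely many points where energy concentrates. The limit $u$ solves (5) with $\alpha=1$.

At a concentration point, rescale by the maximum $s_i$ of $|du_i|$ over a small disc. The limit is a nonconstant finite-energy map on $\mathbb R^2$. It solves the same equation with $f$ replaced by $\vartheta f$, where $\vartheta=\lim s_i^{2-2\alpha_i}\in[0,1]$.

All these limits extend to weak solutions on $S^2$, and so are smooth [Ri]. Their Hopf differentials vanish. Each nonconstant one is therefore a branched conformal immersion with $|H|\le k$, and has $D\ge S(k)$ by Lemma 5. Consequently, if concentration occurs, it occurs at exactly one point $y_*$, and $u$ is constant.

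We exclude this using the failure of Möbius invariance of $E$, as is done for $\alpha$-harmonic maps in [LMM] and [GZ2, Lemma 5.2]. The term $V_f$ is invariant under reparametrization. Varying $u_i$ along the conformal gradient fields of $S^2$ therefore gives
$$\int_{S^2}y\,\Psi_i(|du_i|^2)=0,\qquad \Psi_i(s)=\int_0^sz(1+z)^{\alpha_i-2}\,dz\ \ge\ \max\{0,\tfrac s2-1\}.$$
Away from $y_*$, the function $\Psi_i(|du_i|^2)$ tends to zero locally uniformly. Its integral over a small disc about $y_*$ is bounded below by a positive constant. Taking the inner product of the identity with $y_*$ gives a contradiction.

So the convergence is in $C^1(S^2)$. A nonconstant limit has $\int(1+H^2/4)<8\pi$, and is an embedding by Lemma 5. ∎

Fix $y_0\in S^2$ and put $\mathrm{ev}(u)=u(y_0)$. Given an oriented embedded sphere $\Gamma$, choose a smooth vector field $Z$ equal to the unit normal on $\Gamma$, with $|Z|<1$ elsewhere. Let $\omega=\iota_Z\mathrm{vol}$, so that $V_{\operatorname{div}Z}=\int u^*\omega$.

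**Lemma 8.** *There is $\varepsilon>0$, independent of $\alpha$, such that $\mathrm{ev}$ is null-homotopic on*
$$U_\varepsilon=\Big\{u\in X_\alpha:\ D(u)\le|\Gamma|+\varepsilon,\ \ \int u^*\omega\ge|\Gamma|-\varepsilon\Big\}.$$

*Proof.* Consider maps $u_i\in U_{\varepsilon_i}$, with $\varepsilon_i\to0$ and arbitrary $\alpha_i$, whose energy measures $\mu_i=\frac12|du_i|^2dA$ are balanced. Pass to a subsequence with $\mu_i\rightharpoonup\mu$, and $u_i\rightharpoonup u$ in $W^{1,2}$.

We claim that $\mu$ has no atoms and that $u\in\Gamma$ almost everywhere. In proving this we may replace the $u_i$ by smooth approximations. Note that $\mu_i-u_i^*\omega$ is a nonnegative measure whose mass tends to zero.

Suppose $B_i\subset S^2$ are discs for which the curves $u_i(\partial B_i)$ have bounded length and diameter tending to zero. Coning off these curves gives integral cycles $C_i$ with
$$\mathbf M(C_i)\le\mu_i(B_i)+o(1)=C_i(\omega)+o(1).$$
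A subsequence converges to an integral cycle $C$ with $\mathbf M(C)\le C(\omega)$. This cycle is supported in $\Gamma$, so it is an integer multiple of $\Gamma$ by the constancy theorem. Hence
$$\text{every limit point of }\mu_i(B_i)\text{ is }0\text{ or }|\Gamma|. \tag{6}$$

If $\mu$ has an atom, the Courant–Lebesgue lemma gives such discs with $\mu_i(B_i)$ tending to the mass of the atom. By (6), $\mu$ is then a point mass, which contradicts balancing.

If $u$ is constant, take small discs centered at a point of $\operatorname{spt}\mu$. For almost every radius, Fatou's lemma gives a subsequence that is bounded in $W^{1,2}$ of the boundary circle and converges uniformly there to a constant. This contradicts (6). So $u$ is nonconstant.

Finally, lower semicontinuity gives $\int(1-|Z(u)|)\,|du|^2=0$. Thus $\operatorname{dist}(u,\Gamma)$ has zero gradient and is constant. Since $u$ is nonconstant, this constant is zero. The claim follows.

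By the claim, for each $\eta>0$ we can choose first $\varrho>0$ and then $\varepsilon>0$ so that every balanced $u\in U_\varepsilon$ satisfies
$$\int_{B_\varrho(y_0)}|du|^2<\eta,\qquad\frac1{|B_\varrho|}\int_{B_\varrho(y_0)}\operatorname{dist}(u,\Gamma)^2<\eta .$$
For $u\in U_\varepsilon$, let $\hat u=u\circ\phi_{\xi(u)}^{-1}$ be its balanced reparametrization. Scaling $\xi(u)$ to zero shows that $\mathrm{ev}$ is homotopic to $u\mapsto\hat u(y_0)$.

Now average $\hat u$ over $B_s(y_0)$ for $0\le s\le\varrho$, as in [ScU]. By the Poincaré inequality, all these averages lie within $C\sqrt\eta$ of $M$, and the last lies within $C\sqrt\eta$ of $\Gamma$. For small $\eta$, projecting them to $M$ gives a homotopy to a map that omits a point of $M\cong S^3$. ∎

## 5. An existence criterion

**Proposition 9.** *Let $(a,k)$ be allowed, let $a\le h\le k$, and let $\max(a,0)\le j<k$. Suppose there are numbers $L,G$ with the following properties.*

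* **(A)** *Every geodesic ball of radius at most 3 has $\mathcal A^h<L$ and $\mathcal A^j<G$.*
* **(B)** *No domain bounded by an embedded sphere with $H=th+(1-t)j$, for a constant $t\in[0,1]$, has both $\mathcal A^h\le L$ and $\mathcal A^j=G$.*
* **(C)** $\dfrac{kG-j\kappa}{k-j}<\min\{2S(k),\,2\pi^2k\}$.

*Then there are at least two $h$-spheres.*

*Proof.* Suppose not. Choose a domain $\Omega_0$, bounded by an embedded sphere $\Gamma$, such that every $h$-sphere equals $\Omega_0$. Put $F_0=\mathcal A^h(\Omega_0)$, and take $Z$ and $\varepsilon$ from Lemma 8.

Choose $\kappa'\in(0,\kappa)$ so close to $\kappa$ that $\mathcal A^k(B_3(p))<\kappa'$ for all $p$ and
$$\Lambda:=\frac{kG-j\kappa'}{k-j}<\min\{2S(k),\,kT\}.$$
Applying (A) and Lemma 6(2) to a ball of volume $V_*$ shows that $G>\kappa$. Hence $\Lambda\ge G$.

On $\tilde X_\alpha$ define
$$F=E-V_h,\qquad P=E-jV,\qquad Q=E-kV,$$
$$\mathcal R=\{F\le L,\ P\le G,\ Q\le\Lambda\},\qquad N=\mathcal R\cap\{Q\ge\kappa'\}.$$
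On $N$ we have $E=(kP-jQ)/(k-j)\le\Lambda$. So $V$ and $F$ are bounded there too, uniformly in $\alpha$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to 0 near 0 and equal to 1 on $[\varepsilon^2,\infty)$. Put
$$R=\chi\big((E-|\Gamma|)^2+(V_{\operatorname{div}Z}-|\Gamma|)^2\big).$$
Then $R<1$ implies $u\in U_\varepsilon$.

Given a small $\tau>0$, call the following functions *active* at a point:

* $F$ and $F+\tau R$, always;
* $P$, if $P\ge G-\tau$;
* $Q$, if $Q\le\kappa'+\tau$ or $Q\ge\Lambda-\tau$.

Being active is a closed condition. Call a point *stationary* if some convex combination of the differentials of its active functions vanishes.

Every such combination has the form $(1+O(\tau))\,d(E-V_f)$. Here $f$ lies in $\operatorname{span}(1,h,\operatorname{div}Z)$ and is within $O(\tau)$ of the corresponding convex combination of $h$, $j$ and $k$. The implied constants do not depend on $\alpha$.

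**Step 1.** *There is $\tau>0$ such that, for all $\alpha$ close to 1, every stationary point in $N$ has $R=0$ and $|F-F_0|<\tau/3$.*

Take stationary points $u_i\in N$ with $\tau_i\to0$ and $\alpha_i\to1$. By Lemma 7, a subsequence converges in $C^1$, and we may assume that the values of $V$ converge. In the limit, $0<\kappa'\le Q\le\Lambda<kT$. A constant map has $Q\in kT\mathbb Z$, so the limit is not constant.

The limit therefore parametrizes an embedded sphere $\partial\Omega$ whose mean curvature is a convex combination of $h$, $j$ and $k$. Also $V=|\Omega|+nT$ for some integer $n$. Lemma 6(1) gives
$$\kappa\le\mathcal A^k(\Omega)<|\partial\Omega|\le\Lambda .$$
Both $\mathcal A^k(\Omega)$ and $Q=\mathcal A^k(\Omega)-nkT$ lie in $(0,kT)$, so $n=0$. It follows that $\kappa'<Q<\Lambda$, and $Q$ is inactive for large $i$.

Thus $H=th+(1-t)j$. By (B), the limit has $P<G$, so $P$ is also inactive for large $i$. Hence $H=h$ and $\Omega=\Omega_0$. In particular $F(u_i)\to F_0$, and $R$ vanishes near $u_i$ for large $i$.

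Consequently, once $\tau$ and $\alpha-1$ are small, every stationary point in $N$ is a critical point of $F$ with $R=0$. Fix such a $\tau$. Critical points of $F$ are stationary for every value of the parameter, so the same argument shows that their values tend to $F_0$ as $\alpha\to1$. This proves Step 1.

**Step 2. The initial family.** Choose a positive orthonormal frame $e_1,e_2,e_3$ on $M$. Reparametrize the sphere $y\mapsto\exp_p(r\sum y_ie_i)$ conformally, by the orientation-preserving diffeomorphism fixing $y_0$ and two other chosen points. This reparametrization depends continuously on $(p,r)$ in the smooth topology [ES]. Setting $V=|B_r(p)|$ gives a continuous map
$$\Phi:M\times[r_0,3]\to\tilde X_\alpha .$$
The map $\mathrm{ev}\circ\Phi$ is homotopic to the projection onto $M$.

Take $r_0$ small, and then fix $\alpha$ close to 1. By (A) and Lemma 6(4), the image of $\Phi$ lies in $\mathcal R$, and both ends lie in $\{Q<\kappa'\}$. Moreover $V<V_*$ at $r=r_0$, and $V>V_*$ at $r=3$.

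**Step 3. The flow.** By Step 1, the closed set
$$N'=N\cap\big(\{F\le F_0-\tau/3\}\cup\{F+\tau R\ge F_0+\tau/3\}\big)$$
contains no stationary point. By the Palais–Smale property, there is $\gamma>0$ such that on $N'$ every convex combination of active differentials has norm at least $2\gamma$.

The minimax theorem then gives, at each point of $N'$, a vector of norm at most 1 on which all active differentials are less than $-\gamma$. Extend it to a neighborhood in which these inequalities persist and no further function is active. Patch these fields with the zero field on $\tilde X_\alpha\setminus N'$ by a partition of unity.

The result is a bounded, locally Lipschitz vector field. Along its flow $\eta_t$, every active function is nonincreasing, and on $N'$ it decreases at rate at least $\gamma$. In particular, $\mathcal R$ and $\{Q<\kappa'\}$ are forward invariant.

**Step 4. The contradiction.** By (4) and Lemma 6(2), $V\ne V_*$ on $\{Q<\kappa'\}$. Let $O_-$ be the set of parameters $z$ for which $\eta_t\Phi(z)$ enters $\{Q<\kappa'\}$ with $V<V_*$. Define $O_+$ in the same way with $V>V_*$. These sets are open and disjoint, and each contains one end of $M\times[r_0,3]$.

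For any other $z$, the trajectory stays in $N$, where $F$ is bounded. It must satisfy $F>F_0-\tau/3$ at all times, since otherwise it would remain in $N'$ and $F$ would tend to $-\infty$. Likewise $F+\tau R<F_0+\tau/3$ after a time $t_0$ independent of $z$. Thus $R<2/3$ at time $t_0$.

So $O_-$, $O_+$ and the open set $O_0=\{z:R(\eta_{t_0}\Phi(z))<1\}$ cover $M\times[r_0,3]$. The sets $O_\pm\setminus O_0$ are compact and disjoint. Choose a smooth function equal to $\pm1$ on $O_\pm\setminus O_0$ and on the corresponding end.

A regular level set of this function, at a value in $(-1,1)$, is a closed oriented three-manifold $W\subset O_0$ homologous to an end. Hence $\mathrm{ev}\circ\eta_{t_0}\circ\Phi$ has degree one on $W$. By Lemma 8 it is null-homotopic there. This is a contradiction. ∎

## 6. Proofs of Theorems 1 and 2

### Theorem 1(1)

Choose $c$ with $\max(0.6,\max|h|)\le c<\sqrt{6\sqrt3-10}$. Apply Proposition 9 with $L$ large and
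$$a=-c,\qquad j=0,\qquad k=0.8,\qquad G=\frac{4\pi(3-\sqrt3)}{1+c^2/4}.$$
With $x=c/2<0.314$,
$$v(-c)=\tfrac12\big[(1+x^2)(\tfrac\pi2+\arctan x)+x\big]<1.2,$$
so $(a,k)$ is allowed. We have $4\pi<G<14.7$, while $2\pi^2k>15.7$ and $2S(k)>21$. This gives (A) and (C).

Suppose a sphere with $|H|\le c$ had area $G$. Theorem 3 applies with $w=3-\sqrt3$, for which its constant is $(3+\sqrt3)/8$. Using $\int(H-\bar H)^2\le\int H^2\le c^2G$, we get
$$1-\frac{1+c^2/4}{3-\sqrt3}\le\frac{1+\sqrt3}8\,c^2 .$$
This is equivalent to $c^2\ge6\sqrt3-10$, a contradiction. So (B) holds. ∎

### Theorem 1(2)

Take $L$ large and
$$a=j=0,\qquad k=1,\qquad G=\frac{16\pi}{3(1+b^2/4)}.$$
The pair $(0,1)$ is allowed because $v(0)=\pi/4$. Since $4\pi<G\le16\pi/3<2\pi^2<2S(1)$, conditions (A) and (C) hold.

Suppose a sphere with $0\le H\le b$ had area $G$. The average of $(H-\bar H)^2$ is at most $\bar H(b-\bar H)$. Theorem 3 with $w=4/3$ has constant $3/4$, and gives
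$$\frac14-\frac{3b^2}{16}\le\frac12\bar H(b-\bar H)-\frac14\bar H^2\le\frac{b^2}{12}.$$
Hence $b^2\ge12/13$, a contradiction. So (B) holds. ∎

### Reduction for the remaining cases

Now take $j=a=\min h\ge0$, and write $v=v(a)$. Suppose $k>b$ and $kv<1$.

Take $L$ slightly larger than $S_\delta(a)(1-av)$. A domain as in (B) has $H\ge a$, so $|\Omega|\le v|\partial\Omega|$ by (2). If $\mathcal A^h(\Omega)\le L$, it follows that $|\partial\Omega|\le L/(1-bv)$, and therefore
$$\mathcal A^a(\Omega)\le L+(b-a)|\Omega|\le L\,\frac{1-av}{1-bv}.$$
Take $G$ slightly larger than the right side. Then (B) holds, and (A) follows from Lemma 6(3).

If $k\ge1.02$, then $2S(k)<2\pi^2k$. Substituting $G$ and $\kappa$ in (C) and dividing by $S(a)$, we see that it suffices to find $k\ge1.02$, with $k>b$ and $kv<1$, such that
$$1+(\lambda-1)\frac{k(1-av)}{k-a}<\frac{2(4+a^2)}{4+k^2},\qquad\text{where }\ \lambda=\frac{4+a^2}{4\delta+a^2}\cdot\frac{1-av}{1-bv}\ge1 . \tag{7}$$

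Put $\sigma=\sqrt{4\delta+a^2}$ and $t=a/\sigma=\cos r$. Then
$$1-av=\frac{\sin r-r\cos r}{\sin^3r},\qquad\sigma v=\frac{r-\sin r\cos r}{\sin^3r}.$$
We have
$$1-av\le\frac2{(1+t)(2+t)},\qquad\sigma v\le2(1-av). \tag{8}$$
The first is the classical inequality $r\ge3\sin r/(2+\cos r)$. The second holds because $2(\sin r-r\cos r)-(r-\sin r\cos r)$ vanishes at $0$ and has derivative $2\sin r\,(r-\sin r)\ge0$.

If $b-a\le\epsilon\sigma$ with $\epsilon<\frac12$, and $k\ge a+\beta\sigma$ with $\beta>0$, then (8) gives
$$\lambda\le\frac{4+a^2}{\sigma^2(1-2\epsilon)},\qquad\frac{k(1-av)}{k-a}\le\frac{2(t+\beta)}{\beta(1+t)(2+t)}. \tag{9}$$
It also gives $(a+\beta\sigma)v<1$ whenever $\beta<\frac12$.

### Theorem 1(3)

If $a\le\frac34$, then $b<0.93$ and case (2) applies. Otherwise take $\delta=1$, $\epsilon=\frac1{12}$, $\beta=\frac3{20}$, and $k=a+\beta\sigma>1.02$.

By (9), $\lambda\le\frac65$. The second bound in (9) is increasing in $t\in[0,1]$, so it is at most $\frac{23}9$. The left side of (7) is therefore at most $\frac{68}{45}$. The right side is at least
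$$\frac2{(1+\beta)^2}=\frac{800}{529}>\frac{68}{45}. \qquad∎$$

### Theorem 2

Take $\delta=\frac34$, $\epsilon=\frac1{40}$, $\beta=\frac13$, and $k=\max\{1.02,\ a+\sigma/3\}$. Since $v\le v(0)<0.91$, we have $kv<1$ for either value of $k$.

Here $(4+a^2)/\sigma^2=(4-t^2)/3$, so $\lambda\le\frac{20}{57}(4-t^2)$. The second bound in (9) is less than $1.36$, because $1.36t^2-1.92t+0.72$ has negative discriminant. Thus the left side of (7) is at most $1.56-0.48t^2$.

If $k=1.02$, the right side of (7) is at least $8/5.0404>1.58$, and (7) holds.

If $k=a+\sigma/3$, the right side equals $6(4-t^2)/(13+6t-3t^2)$. It exceeds $1.56-0.48t^2$ exactly when
$$31-78t+41t^2+24t^3-12t^4>0 .$$
On $[0,1]$ we have $24t^3-12t^4\ge12t^3\ge16t-\frac{64}9$. So the polynomial is at least $41t^2-62t+\frac{215}9$, which has negative discriminant. This proves (7), and hence the theorem. ∎
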